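\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fh}{\mathfrak h}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Def}{Def}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\numberwithin{equation}{section}

\title{Multiplier rigidity for cohomologically hyperbolic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a multiplier rigidity theorem for rational maps in arbitrary dimension. Let $f$ be a cohomologically hyperbolic self-map of a complex projective manifold, preserving neither a distribution nor an affine connection. Then every first-order deformation of $f$ that fixes the multipliers of its cycles is trivial. We deduce a form of McMullen's theorem for families of endomorphisms of projective manifolds, and a spectral rigidity theorem for hyperk\"ahler automorphisms. The proof compares periodic orbits with the Galois group of a cocycle of jets, by means of intersection theory on spaces of orbit segments.
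\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview of the problem}
Can an algebraic dynamical system be deformed without changing the multipliers of its periodic points? For rational maps of $\PP^1$ of degree at least $2$, McMullen \cite{Mc} showed that this happens only in the flexible Latt\`es families. Ji and Xie \cite{JX} later proved that the multipliers determine a generic rational map.

In higher dimension the question has been studied one class of maps at a time. For endomorphisms of $\PP^k$, Hutz \cite{Hu} constructed isospectral families. Gauthier, Taflin and Vigny \cite{GTV} proved that a generic map is determined by its multipliers up to finitely many choices (see also \cite{GT}). For invertible maps, Cantat and Dujardin \cite{CD} proved rigidity for complex H\'enon maps, and for their compositions when the multi-Jacobian is fixed. They follow a family to infinity in parameter space and show that a Lyapunov exponent diverges. This needs a normal form and a good control of degenerations, and neither is available for a general rational map.

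Here we give a different argument, which takes place at a single map. It applies in every dimension, to invertible and non-invertible maps, with or without points of indeterminacy.

\subsection{Cohomological hyperbolicity and deformations}
Let $f\colon X\dashrightarrow X$ be a dominant rational self-map of a complex projective manifold of dimension $k\geq1$. Given an ample class $H$, put
\[
\deg_p(f^n)=((f^n)^*H)^p\cdot H^{k-p},\qquad \lambda_p=\lim_{n\to\infty}\deg_p(f^n)^{1/n},
\]
where the product is computed on a resolution of $f^n$. The map $f$ is \emph{cohomologically hyperbolic} if one of the dynamical degrees $\lambda_0,\dots,\lambda_k$ is strictly larger than all the others. We denote it by $\lambda=\lambda_q$. Examples include polarized endomorphisms, loxodromic birational maps of surfaces, regular automorphisms of $\C^k$, and positive entropy automorphisms of projective hyperk\"ahler manifolds.

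Let $U$ be a Zariski open set on which $f$ is defined. A \emph{simple cycle in $U$} is a pair $(x,n)$, $n\geq1$, such that the orbit of $x$ stays in $U$, $f^n(x)=x$, and $1$ is not an eigenvalue of $Df^n_x$. A simple cycle can be followed under deformations of $f$.

A \emph{first-order deformation} of $f$ is an expression $f_t=f+tw$, where $t^2=0$ and $w$ is a rational section of $f^*TX$. Its poles are arbitrary, so this notion covers deformations that raise the degree of $f$ or that deform $X$. The deformation is \emph{trivial} if
\[
w=\alpha\circ f-Df(\alpha)
\]
for some rational vector field $\alpha$. It is \emph{isospectral} if there is a non-empty Zariski open set $U$ such that the trace of $Df_t^n$ is independent of $t$ along every simple cycle $(x,n)$ in $U$. Trivial deformations are isospectral.

\subsection{Multiplier rigidity}
An \emph{invariant distribution} is a rational field of tangent subspaces $\mathcal D_x$, with $0<\dim\mathcal D_x<k$, such that $Df_x(\mathcal D_x)=\mathcal D_{f(x)}$. An \emph{invariant connection} is a rational connection $\nabla$ on $TX$ such that $f^*\nabla=\nabla$.

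\begin{mthm}\label{A}
Let $f$ be a cohomologically hyperbolic rational self-map of a complex projective manifold. If $f$ has no invariant distribution and no invariant connection, then every isospectral first-order deformation of $f$ is trivial.
\end{mthm}

Neither assumption can be dropped. Flexible Latt\`es maps have an invariant connection, and their products with other maps have invariant distributions. On $\PP^1$, the maps of degree at least $2$ with an invariant connection are the monomial, Chebyshev and Latt\`es maps (see \cite{Ca}).

We do not classify the exceptional maps in higher dimension. In \S\ref{plane} we check that no loxodromic automorphism of $\C^2$ is exceptional, so the multi-Jacobian plays no role in Theorem~\ref{A}.

\subsection{Isospectral families}
For maps with indeterminacies our conclusion is only infinitesimal: we do not prove that isospectral families are birationally isotrivial. For morphisms we can go further.

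A \emph{family of endomorphisms} is a smooth projective morphism $\cX\to S$ with connected fibers, over a smooth irreducible variety, together with an $S$-endomorphism $F$ inducing surjective maps $f_s\colon X_s\to X_s$. It is \emph{isospectral} if the traces of its simple cycles are locally constant in $s$.

\begin{mthm}\label{B}
Let $(X_s,f_s)_{s\in S}$ be an isospectral family of endomorphisms. Suppose that for very general $s$ the map $f_s$ satisfies the assumptions of Theorem~\ref{A}, and that there is no non-zero effective divisor $D$ with $f_s^*D\leq D$. Then the pairs $(X_s,f_s)$ are all isomorphic, for $s$ in a dense Zariski open subset of $S$.
\end{mthm}

The condition on divisors holds for every polarized endomorphism. In the next statement all the assumptions of Theorem~\ref{A} can be verified. We write $\Def(X,f)$ for the germ of the universal deformation space of the pair $(X,f)$.

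\begin{mthm}\label{C}
Let $f$ be a positive entropy automorphism of a projective irreducible hyperk\"ahler manifold $X$, fixing no non-zero class in $\mathrm{NS}(X)_\Q$. Then the traces of finitely many simple cycles define an embedding of $\Def(X,f)$ into an affine space.
\end{mthm}

The assumption on classes is automatic when the Picard number is $2$. Such automorphisms exist in every deformation type with $b_2\geq5$, by \cite{AV}.

\subsection{Periodic orbits and Galois groups}\label{introD}
A \emph{cocycle} is a rational map $A\colon X\dashrightarrow\GG$ to a connected linear algebraic group. We put $A_n(x)=A(f^{n-1}x)\cdots A(x)$. Fix rational functions $\pi=(\pi_1,\dots,\pi_k)$ that are local coordinates at a general point. We say that $A$ \emph{contains the derivative} if there is a homomorphism $M\colon\GG\to\GL_k(\C)$ such that $M(A(x))=Df_x$ in these coordinates.

A cocycle has a Galois group $G_x\subset\GG$ at a general point $x$ (see \S\ref{hull}). This group contains $A_n(x)$ whenever $x$ has period $n$ and its orbit stays in a suitable open set. Our main tool is a converse.

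\begin{mthm}\label{D}
Let $f$ be cohomologically hyperbolic and let $A$ be a cocycle containing the derivative. Let $U$ be a non-empty Zariski open set on which $f$ and $A$ are defined. Let $\psi$ be a regular function on $U\times\GG$ such that $\psi(x,A_n(x))=0$ for every simple cycle $(x,n)$ in $U$. Then, for general $x$,
\[
\det(1-M(g))\,\psi(x,g)=0\qquad\text{for all } g\in G_x .
\]
\end{mthm}

This is an algebraic counterpart of the Liv\v sic theorems of hyperbolic dynamics \cite{Ka}, but we construct no hyperbolic set and no invariant measure. We consider instead curves of long orbit segments that satisfy all but one of the $k$ equations of periodicity. Cohomological hyperbolicity implies that such a curve has very small degree at intermediate times. Siu's inequality then forces it to meet the last equation often, and at points where $\psi\neq0$.

Two ideas are borrowed. The degree estimate comes from the recursive inequalities of Matsuzawa and Wang \cite{MW} and of Xie \cite{Xi}, who used them to prove that periodic points are Zariski dense. Volume inequalities are also used by Li \cite{Li} to count periodic points. Our use of Siu's inequality to perturb a nef class is modeled on Yuan's proof of equidistribution for small points \cite{Yu}.

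\subsection{Logical structure}
Section~\ref{prel} contains preliminaries, and Theorem~\ref{D} is proved in Section~\ref{dens}. In Section~\ref{rig} we apply it to the $2$-jets of $f_t$ and obtain Theorem~\ref{A}. Theorems~\ref{B} and~\ref{C} are derived from Theorem~\ref{A} in Section~\ref{cons}.

\section{Degrees and cocycles}\label{prel}

In Sections \ref{prel} to \ref{rig}, $f$ is cohomologically hyperbolic.

\subsection{Some facts on degrees}
We use the following results.
\begin{enumerate}
\item[(F1)] If $\alpha,\beta$ are nef classes on a projective variety of dimension $d$ and $\alpha^d>d\,\alpha^{d-1}\beta$, then $\alpha-\beta$ is big (Siu; see \cite[Thm 2.2.15]{La}).
\item[(F2)] If $\alpha,\beta,\gamma_1,\dots,\gamma_{d-p}$ are nef and $\gamma=\gamma_1\cdots\gamma_{d-p}$, then
$(\beta^d)(\alpha^p\gamma)\leq C_d\,(\alpha^p\beta^{d-p})(\beta^p\gamma)$ (see \cite{Da}).
\item[(F3)] The closure of $\{(x,fx,\dots,f^jx)\}$ in $X^{j+1}$ has degree at most $\lambda^{j+o(j)}$ with respect to the sum of the pullbacks of $H$ \cite[Thm 1]{DS}.
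\item[(F4)] Every $f$-invariant rational function is constant.
\end{enumerate}
To see (F4), apply the product formula \cite{DN} to a non-constant invariant function. It gives $\lambda_p=\max(\lambda'_p,\lambda'_{p-1})$, where the $\lambda'_p$ are the relative degrees, so the largest $\lambda_p$ would be attained twice.

\subsection{Curves of orbits}
For an open set $U$ on which $f$ is defined, let
\[
U_n=\{(z_0,\dots,z_n)\in U^{n+1}\;;\;z_{i+1}=f(z_i)\}.
\]
This is a closed subvariety of $U^{n+1}$, and $z_0$ identifies it with an open subset of $U$. A rational map from a smooth projective curve $\Sigma$ to $U_N$ gives morphisms $z_i\colon\Sigma\to X$. We set $h_i=\deg z_i^*H$.

The next lemma is a special case of the inequalities of \cite{MW,Xi}. We include the short proof.

\begin{lem}\label{middle}
If $U$ is small enough, there exist $C>0$ and $0<\theta<1$ such that, for every such curve and every $j\leq N/2$,
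\[
\sum_{i=j}^{N-j}h_i\leq C\theta^j(h_0+h_N).
\]
\end{lem}

\begin{proof}
Write $H_i=(f^i)^*H$, on a model where the relevant iterates are resolved. We have $(H_0+H_{2m})^k\geq\deg_q(f^{2m})$. By (F2) with $\alpha=H_{2m}$ and $\beta=H_m$,
\[
H_{2m}^p\,H_m\,H_0^{k-1-p}\leq C\deg_p(f^m)\deg_{p+1}(f^m).
\]
Since $\lambda_p\lambda_{p+1}<\lambda^2$ for all $p$, (F1) shows that $H_0+H_{2m}-4H_m$ is big for large $m$. Fix such an $m$. The classes $CH_0-H_1$ and $CH_1-H_0$ are also big for large $C$.

Represent these three classes by effective $\Q$-divisors. Take $U$ disjoint from their images, and such that the model is an isomorphism over $U$. Then
\[
4h_{i+m}\leq h_i+h_{i+2m},\qquad C^{-1}h_i\leq h_{i+1}\leq Ch_i .
\]
Let $b=\lfloor N/m\rfloor$. The numbers $u_a=h_{am}-2^{-a}h_0-2^{a-b}h_{bm}$ satisfy $4u_a\leq u_{a-1}+u_{a+1}$ and $u_0,u_b\leq0$. Hence $u_a\leq0$ for all $a$. It follows that $h_i\leq C'(\theta^ih_0+\theta^{N-i}h_N)$ with $\theta=2^{-1/m}$, and we sum over $i$.
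\end{proof}

The lemma remains true, with another constant $C$, if we shrink $U$ or change the ample class $H$.

\subsection{The Galois group of a cocycle}\label{hull}
The following construction is standard in difference Galois theory. Let $A$ be a cocycle, and define $F_A(x,p)=(f(x),A(x)p)$ on $X\times\GG$.

\begin{pro}\label{torsor}
There exist an algebraic subgroup $G\subset\GG$, a non-empty open set $U$, and a closed subvariety $P\subset U\times\GG$ such that:
\begin{enumerate}
\item $P\to U$ is a principal $G$-bundle for right multiplication;
\item $A(x)P_x=P_{f(x)}$ whenever $x,f(x)\in U$;
\item for very general $x$, every point of $P_x$ has a Zariski dense $F_A$-orbit in $P$.
\end{enumerate}
\end{pro}

\begin{proof}
By \cite[Thm 4.1]{AC}, there is an $F_A$-invariant dominant rational map $\tau\colon X\times\GG\dashrightarrow T$ such that the orbit of a very general point is dense in its fiber. Thus $\C(T)$ is the field of $F_A$-invariant functions, and it is stable under right translations. By Weil's regularization theorem we may assume that $\GG$ acts on $T$ and that $\tau$ is equivariant.

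By (F4), the $\GG$-invariant rational functions on $T$ are constant. By Rosenlicht's theorem we may therefore take $T=G\backslash\GG$. Equivariance implies that $\tau$ is regular on a set of the form $U\times\GG$. Let $P$ be the fiber over the base point. All fibers are right translates of $P$, and the three properties follow.
\end{proof}

Put
\[
\cG=\{(x,x',g)\in U\times U\times\GG\;;\;gP_x=P_{x'}\},\qquad G_x=\cG_{x,x}.
\]
The variety $\cG$ is closed, and smooth over $U\times U$ with fibers of dimension $e=\dim G$. Each $G_x$ is conjugate to $G$. By (3), for very general $x$,
\begin{equation}\label{dense}
\text{the points }(f^nx,A_n(x)),\ n\geq0,\text{ are Zariski dense in }\cG_{x,\cdot}\simeq P.
\end{equation}
Let $\GG$ act on a variety $\mathcal Z$. We will use two consequences of this construction.
\begin{enumerate}
\item[(G1)] If $G$ fixes a point $\xi\in\mathcal Z$, then $\sigma(x)=P_x\cdot\xi$ is a rational map $X\dashrightarrow\mathcal Z$ with $\sigma(fx)=A(x)\sigma(x)$.
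\item[(G2)] Let $\mathcal C\subset U\times\mathcal Z$ be closed, with $A(x)\mathcal C_x=\mathcal C_{f(x)}$. Then $G_x$ preserves $\mathcal C_x$ for very general $x$. This follows from \eqref{dense}.
\end{enumerate}

\section{Density of periodic data}\label{dens}

In this section we prove Theorem~\ref{D}.

\subsection{Notation}
We are free to shrink $U$. So we assume that Lemma~\ref{middle} and Proposition~\ref{torsor} hold on $U$, and that $f$ and $\pi$ are \'etale on $U$. Changing $H$, we also assume that $U=X\cap\A^\ell$ for an embedding $X\subset\PP^\ell$ given by $H$. Embed $\GG$ as a closed subgroup of the space $\mathrm{Mat}_r$ of matrices. Then $\pi$, $A$, $M$ and $\psi$ are given by polynomials.

On $U\times U\times\GG$ define
\[
y=\pi(x')-\pi(x)\in\C^k,\qquad \delta=\det(1-M(g)).
\]
The diagonal $\Delta$ is a connected component of $\{y=0\}\subset U\times U$. Choose a regular function $\chi$ on $U\times U$ that equals $1$ on $\Delta$ and $0$ on the other components. Put
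\[
\rho=\delta^2\,\chi(x,x')\,\psi(x,g).
\]
We must show that $\rho$ vanishes on $\cG|_\Delta$.

We also regard $y,\delta,\rho$ as functions on $U_N$, by evaluating them at $(z_0,z_N,A_N(z_0))$. There, $y$ is \'etale wherever $\delta\neq0$. The hypothesis of Theorem~\ref{D} says that
\begin{equation}\label{hyp}
\chi\psi\text{ vanishes at every point of }U_N\text{ where }y=0\text{ and }\delta\neq0.
\end{equation}

\subsection{A local estimate}
The next lemma says that, along a curve of orbits, $\rho/y$ can have a pole only where the orbit leaves $U$, and it bounds the order of this pole. Let $\cO=\C[[s]]$ and let $\nu$ be the valuation of $\C((s))$. The valuation of a vector is the minimum of the valuations of its entries.

\begin{lem}\label{local}
There is a constant $c_1$, independent of $N$, with the following property. Let $(z_0,\dots,z_N)$ be a $\C((s))$-point of $U_N$, and put $m_i=\max(0,-\nu(z_i))$ and $m=\sum_im_i$. Then
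\[
\nu(\rho)\geq\nu(y)-c_1m.
\]
\end{lem}

\begin{proof}
We may assume $\delta\neq0$. The vector fields $\partial/\partial\pi_l$ are regular on $U_1\subset\A^{2\ell}$, so they raise the degree of a polynomial by a bounded amount. Expand $z_i$, $z_{i+1}$ and $\pi(z_{i+1})$ in Taylor series with respect to the increment of $\pi(z_i)$. The coefficients of order $p\geq1$ then have valuation at least $-cp(m_i+m_{i+1})$, for a fixed integer $c$. In particular, if the increment of $\pi(z_i)$ is divisible by $s^{b+c(m_i+m_{i+1})}$ with $b\geq0$, then these three increments are divisible by $s^b$.

Put $R=2cm$. By induction on $i$ we obtain a formal orbit segment $(z_i(\zeta))_{i\leq N}$, in $k$ variables $\zeta$, such that $\pi(z_0(\zeta))=\pi(z_0)+s^R\zeta$ and all the non-constant coefficients of $z_i(\zeta)$ and $\pi(z_i(\zeta))$ lie in $\cO$. Consider
\[
\Theta(\zeta)=\pi(z_N(\zeta))-\pi(z_0(\zeta)).
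\]
We have $\Theta(0)=y$, and $J=\det D\Theta(0)=\pm s^{kR}\delta$ belongs to $\cO$.

Suppose first that $\nu(y)\leq2\nu(J)$. Then $\nu(\delta^2)\geq\nu(y)-2kR$. Moreover $\nu(\chi\psi)\geq-c'm$ for a fixed $c'$, because $\chi\psi$ has bounded degree in each $z_i$. The estimate follows.

Suppose now that $\nu(y)>2\nu(J)$. Hensel's lemma \cite[Ch.~III, \S4.5]{Bo} gives $\zeta^*\in sJ\cO^k$ with $\Theta(\zeta^*)=0$. We have $\det D\Theta(\zeta^*)\equiv J$ modulo $sJ$, so this determinant is non-zero. Thus $z^*=(z_i(\zeta^*))$ is a $\C((s))$-point of $\{y=0,\ \delta\neq0\}\subset U_N$. This scheme is finite and reduced over $\C$, so $z^*$ is a constant point.

Since $z_i\equiv z_i^*$ modulo $s$, our orbit segment is an $\cO$-point of $U_N$ centered at $z^*$. The components of $y$ are local coordinates at $z^*$, and $\chi\psi$ vanishes at $z^*$ by \eqref{hyp}. Hence $\nu(\rho)\geq\nu(y)$.
\end{proof}

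\subsection{Test curves}
From now on we argue by contradiction, and assume that $\rho$ does not vanish identically on $\cG|_\Delta$. Let $j$ be a large integer. All constants below are independent of $j$ and $N$.

We record the first $j$ and the last $j$ steps of an orbit segment, together with the value of the cocycle on its middle part. Set
\[
W=\{(z_0,\dots,z_j;\,z'_0,\dots,z'_j;\,g)\in U_j\times U_j\times\GG\;;\;(z_j,z_0',g)\in\cG\}.
\]
For $N\geq2j$ there is a natural map
\[
\iota_N\colon U_N\to W,\qquad z\mapsto(z_0,\dots,z_j;\,z_{N-j},\dots,z_N;\,A_{N-2j}(z_j)).
\]
By \eqref{dense}, the images of the $\iota_N$ are Zariski dense in $W$.

We regard $y,\delta,\rho$ as functions on $W$ through the map
\[
W\to\cG,\qquad (z;z';g)\mapsto\bigl(z_0,\ z'_j,\ A_j(z_0')\,g\,A_j(z_0)\bigr).
\]
This agrees with their definition on $U_N$. The map is a base change of the dominant \'etale map $(z_0,z_0')\mapsto(z_0,f^jz_0')$. Therefore $W$ is smooth of dimension $2k+e$, and $y\colon W\to\C^k$ is a submersion.

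The locus $\{z_0=z_j'\}\subset W$ is the pullback of $\cG|_\Delta$ to $U_{2j}$. It has an irreducible component $Z$ on which $\rho\not\equiv0$. This component dominates $U_{2j}$, with fibers of dimension $e$.

We embed $W$ in $(\PP^\ell)^{2j+2}\times\PP^{r^2}$. Let $E$ be the sum of the hyperplane classes of all the factors. Let $I$ be the sum of those of the three \emph{inner} factors $z_j$, $z_0'$ and $g$. On $Z$ we have $z_j=f^{2j}(z_0')$, so the projection formula gives
\begin{equation}\label{lower}
I^{k+e}\cdot\overline Z\geq\deg_q(f^{2j})=\lambda^{2j+o(j)}.
\end{equation}

For $a=(a_2,\dots,a_k)\in\C^{k-1}$, let
\[
W_a=\{y_i=a_iy_1,\ 2\leq i\leq k\}\subset W.
\]
It is smooth of dimension $d=k+e+1$, and $Z$ is a component of the smooth divisor $\{y_1=0\}\subset W_a$. Let $Y$ be the component of $W_a$ containing $Z$. A \emph{test curve} is an irreducible curve in some $U_N$, $N\geq2j$, whose image under $\iota_N$ lies in $Y$.

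\begin{lem}\label{curves}
We have $E^d\cdot\overline Y\leq\lambda^{2j+o(j)}$. For a suitable choice of $a$, the images of the test curves are Zariski dense in $Y$.
\end{lem}

\begin{proof}
By (F3), the closure of $U_j\times U_j\times\mathrm{Mat}_r$ has $E$-degree at most $\lambda^{2j+o(j)}$. Inside it, $Y$ is a component of a locus defined by equations of bounded degree. The first assertion follows from B\'ezout's inequality.

Let $W^*\subset W$ and $U_N^*\subset U_N$ be the open sets where $y_1\delta\neq0$. The set $W^*$ meets $Y$, since $\delta\not\equiv0$ on $Z$. The images of the $U_N^*$ are dense in $W^*$. On $U_N^*$ the map $y$ is \'etale, so the map
\[
\kappa=(y_2/y_1,\dots,y_k/y_1)
\]
is smooth with one-dimensional fibers. In particular, every non-empty $U_N^*$ is irreducible and dominates $\A^{k-1}$. It follows that the generic fibers of $\kappa$ on the $U_N^*$ have dense image in the generic fiber of $\kappa$ on $W^*$.

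All these objects are defined over a countable algebraically closed subfield of $\C$. Choose $a_2,\dots,a_k$ algebraically independent over it. Then the fibers over $a$ are obtained from the generic fibers by extension of scalars, which preserves density.
\end{proof}

\subsection{A big divisor}
Fix $a$ as in Lemma~\ref{curves}. The rational function $\varphi=\rho/y_1$ on $Y$ has a pole along $Z$.

Let $\mathrm{Pol}_c$ be the space of functions on $Y$ given by polynomials of degree at most $c$ in each of the $2j+3$ blocks of variables. Fix an integer $c\geq c_1$, independent of $j$, such that $\rho$ and $y_1$ belong to $\mathrm{Pol}_c$. Let $\widetilde Y\to\overline Y$ be a resolution on which $\mathrm{Pol}_c+\C\varphi$ generates an invertible sheaf. Let $\partial$ be the pullback of the sum of the hyperplanes at infinity, a divisor of class $E$. The space $\mathrm{Pol}_c$ generates $\mathcal O_{\widetilde Y}(c\partial)$. So the sheaf generated by $\mathrm{Pol}_c+\C\varphi$ is $\mathcal O_{\widetilde Y}(c\partial+D)$, where:
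\begin{itemize}
\item $D$ is effective and contains the strict transform of $Z$;
\item $cE+D$ is nef, being generated by its sections;
\item $2cE-(cE+D)$ is an effective class, because $y_1(\mathrm{Pol}_c+\C\varphi)\subset\mathrm{Pol}_{2c}$.
\end{itemize}

\begin{lem}\label{big}
Put $u=\theta^{-j/3}$. For large $j$, the class $uI+D-u^{-1}E$ is big on $\widetilde Y$.
\end{lem}

\begin{proof}
Apply (F1) to the nef classes $\alpha=uI+(cE+D)$ and $\beta=(c+u^{-1})E$. The class $E-I$ is nef and $2cE-(cE+D)$ is effective. Hence every monomial of degree $d$ in $I$, $E$ and $cE+D$ is at most $(2c)^dE^d$. Expanding in powers of $u$, we get
\[
\alpha^d-d\,\alpha^{d-1}\beta\ \geq\ u^{d-1}\bigl(d\,I^{d-1}\cdot D-Cu^{-1}E^d\bigr).
\]
By \eqref{lower}, $I^{d-1}\cdot D\geq\lambda^{2j+o(j)}$. By Lemma~\ref{curves}, $E^d\leq\lambda^{2j+o(j)}$. Since $u$ grows exponentially with $j$, the right-hand side is positive for large $j$.
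\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{D}}
By Lemmas~\ref{curves} and~\ref{big}, there is a test curve on which $y_1\rho\not\equiv0$, whose smooth projective model $\Sigma$ lifts to $\widetilde Y$, and such that
\begin{equation}\label{final}
u^{-1}E\cdot\Sigma\leq uI\cdot\Sigma+D\cdot\Sigma.
\end{equation}
At a place $\nu$ of $\Sigma$, define $m_i(\nu)$ as in Lemma~\ref{local}. Then $\sum_\nu m_i(\nu)=h_i$. Also $E\cdot\Sigma\geq h_0+h_N$ and $E\cdot\Sigma>0$.

The inner coordinates on $\Sigma$ are $z_j$, $z_{N-j}$ and $A_{N-2j}(z_j)$. The last one has bounded degree in each of $z_j,\dots,z_{N-j}$, so
\[
I\cdot\Sigma\leq C\sum_{i=j}^{N-j}h_i.
\]
On $Y$ we have $y=y_1\cdot(1,a_2,\dots,a_k)$. Hence Lemma~\ref{local} gives $-\nu(\varphi)\leq c\sum_{i=0}^Nm_i(\nu)$. The multiplicity $\nu(\partial)$ is at least the sum of the $m_i(\nu)$ over $i\leq j$ and $i\geq N-j$. Therefore
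\[
D\cdot\Sigma=\sum_\nu\max\bigl(0,\,-\nu(\varphi)-c\,\nu(\partial)\bigr)\leq c\sum_{j<i<N-j}h_i .
\]
By Lemma~\ref{middle}, both $I\cdot\Sigma$ and $D\cdot\Sigma$ are at most $C\theta^jE\cdot\Sigma$. Now \eqref{final} gives $1\leq 2Cu^2\theta^j=2C\theta^{j/3}$, which is false for large $j$. \qed

\section{Multiplier rigidity}\label{rig}

\subsection{The cocycle of jets}
Let $V=\C^k$. Let $\GG$ be the group of invertible jets, modulo $t^2$ and terms of order $3$ in $(\zeta,t)$, of maps $(\zeta,t)\mapsto(g(\zeta,t),t)$ fixing the origin. Its elements are
\[
g(\zeta,t)=M\zeta+tb+\tfrac12Q(\zeta,\zeta)+tB\zeta,
\]
with $M\in\GL(V)$, $b\in V$, $Q\in S^2V^*\otimes V$ and $B\in\mathrm{End}(V)$. It is the semidirect product of $\GL(V)$ and the unipotent group $\mathbb U=\{M=1\}$, whose law is
\begin{equation}\label{law}
(b,Q,B)\,(b',Q',B')=\bigl(b+b',\ Q+Q',\ B+B'+Q(b',\cdot)\bigr).
\end{equation}

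Given a deformation $f_t=f+tw$, let $A(x)\in\GG$ be the jet of $f_t$ at $x$, in the coordinates $\pi-\pi(x)$ and $\pi-\pi(fx)$. Then $A$ is a cocycle containing the derivative, and $A_n(x)$ is the jet of $f_t^n$.

Suppose that $1-M$ is invertible. The fixed point of $g$ is $t(1-M)^{-1}b$, and the trace of the derivative at this point is $\tr M+t\Psi(g)$, where
\[
\Psi(g)=\tr\bigl(B+Q((1-M)^{-1}b,\cdot)\bigr).
\]
By this description, $\Psi$ is invariant under conjugation in $\GG$. If $f_t$ is isospectral, Theorem~\ref{D} applies to the regular function $\psi=\det(1-M)\Psi$. We obtain
\begin{equation}\label{psi}
\Psi(g)=0\quad\text{for all }g\in G\text{ with }\det(1-M(g))\neq0.
\end{equation}

We will use two affine actions of $\GG$. The first is on $V$, by $\alpha\mapsto M\alpha+b$. The second is on Christoffel symbols $\Gamma\in V^*\otimes V^*\otimes V$, by
\[
\Gamma\mapsto(M\Gamma-Q)(M^{-1}\cdot,M^{-1}\cdot).
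\]
By (G1), if $G$ has a fixed point for the first action then $f_t$ is trivial. If it has a fixed point for the second, then $f$ has an invariant connection.

\subsection{Prolongations}
The \emph{first prolongation} of a Lie algebra $\fl\subset\mathrm{End}(V)$ is
\[
\fl^{(1)}=\{Q\in S^2V^*\otimes V\;;\;Q(v,\cdot)\in\fl\text{ for all }v\in V\}.
\]
We need the following consequence of the classification of Cartan and Kobayashi--Nagano \cite{KN} (the tables are reproduced in \cite[\S4.3]{Le}). \emph{If $\fl$ is irreducible and $\fl^{(1)}\neq0$, then either $\fl$ contains the identity, or $\dim V\geq2$ and $\fl$ is $\mathfrak{sl}(V)$ or $\mathfrak{sp}(V)$.} In the last two cases $\fl^{(1)}$ is, respectively, the trace-free part of $S^2V^*\otimes V$ or $S^3V^*$. It is then irreducible, of dimension larger than $\dim V$.

\begin{lem}\label{prol}
Let $L\subset\GL(V)$ be an irreducible algebraic subgroup, possibly disconnected, whose Lie algebra satisfies $\fl^{(1)}\neq0$. Then:
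\begin{enumerate}
\item $\det(1-l)$ does not vanish identically on the identity component $L^0$;
\item the $\fl$-modules $V$ and $\fl^{(1)}$ have no irreducible constituent in common.
\end{enumerate}
\end{lem}

\begin{proof}
The group $L$ is reductive. Write $V=\bigoplus V_i$ as a sum of irreducible $\fl$-modules. Let $\fh_i\subset\fl$ be the ideal of elements that vanish on all the summands other than $V_i$. If $Q\in\fl^{(1)}$ and $i\neq i'$, symmetry gives $Q(V_i,V_{i'})\subset V_i\cap V_{i'}=0$. Hence $\fl^{(1)}=\bigoplus\fh_i^{(1)}$, and we may assume that $\fh_1^{(1)}\neq0$.

Since $\fh_1$ is an ideal in a reductive algebra, $V_1$ is a sum of copies of one irreducible $\fh_1$-module. Suppose that there are at least two copies, and let $Q\in\fh_1^{(1)}$. For $v$ in one copy, the same symmetry argument shows that $Q(v,\cdot)\in\fh_1$ vanishes on another copy. It then vanishes on all of them, so $Q=0$. Thus $\fh_1$ acts irreducibly on $V_1$.

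As $\fh_1$ kills the other summands, $V_1$ is a whole isotypic component of $V$. The group $L$ permutes the isotypic components transitively, so all the pairs $(\fh_i,V_i)$ are conjugate. The classification therefore applies to each of them.

In every case $\fh_i$ contains an element that is invertible on $V_i$, which gives (1). If $\fh_i$ contains the identity of $V_i$, this element acts by $-1$ on $\fh_i^{(1)}$, and with eigenvalues in $\{0,1\}$ on $V$. Otherwise $\fh_i^{(1)}$ is an irreducible $\fh_i$-module of dimension larger than $\dim V_i$, so it does not occur in $V$. This gives (2).
\end{proof}

\subsection{Proof of Theorem~\ref{A}}
Assume that $f_t$ is isospectral and non-trivial. Take $G=G_x$ for a very general point $x$. Put $L=M(G)$ and $G_u=G\cap\mathbb U$. By \eqref{law}, the map $(b,Q)$ sends $G_u$ onto an $L$-invariant linear subspace
\[
\mathfrak n\subset V\oplus(S^2V^*\otimes V).
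\]

\smallskip\noindent\textbf{Step 1.} \emph{The second projection $\mathfrak q$ of $\mathfrak n$ is contained in $\fl^{(1)}$.}

The image of $P$ under $M$ is a reduction of the frame bundle of $U$, and it is invariant under $Df$. For $x'\in U$, let $\mathcal C_{x'}$ be the set of Christoffel symbols at $x'$ of the local connections preserving this reduction. The $\mathcal C_{x'}$ form a closed algebraic bundle of affine spaces, which is invariant under $A$. The space $\mathcal C_x$ is directed by $V^*\otimes\fl$, and by (G2) it is preserved by $G$. An element $(b,Q,B)\in G_u$ acts on it as the translation by $-Q$. So $Q\in V^*\otimes\fl$, and since $Q$ is symmetric it lies in $\fl^{(1)}$.

\smallskip\noindent\textbf{Step 2.} \emph{We have $\mathfrak n=V\oplus\mathfrak q$, with $\mathfrak q\neq0$.}

Since $f$ has no invariant distribution, (G1) applied to Grassmannians shows that $L$ is irreducible, hence reductive. By Mostow's theorems on Levi subgroups \cite{Mo}, we may conjugate $G$ by an element of $\mathbb U$ so that $G=L\ltimes G_u$, with $L\subset\GL(V)\subset\GG$. This changes neither $\mathfrak n$ nor \eqref{psi}.

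If $b=0$ on $G_u$, then $G$ fixes $0\in V$ and $f_t$ is trivial. So the first projection of $\mathfrak n$ is non-zero, and by irreducibility it equals $V$. If $\mathfrak q=0$, then $G$ fixes the Christoffel symbol $0$ and $f$ has an invariant connection. So $\mathfrak q\neq0$, and Lemma~\ref{prol} applies. By its second assertion, $\mathfrak n$ is the direct sum of its two projections.

\smallskip\noindent\textbf{Step 3.} \emph{Conclusion.}

Choose $Q\in\mathfrak q$ and $b\in V$ such that $B=Q(b,\cdot)\neq0$. By Step~1, $B\in\fl$. By Step~2, $G_u$ contains elements of the form $(0,Q,*)$ and $(b,0,*)$. By \eqref{law}, their commutator is $(0,0,B)$.

Thus for every $l\in L^0$ the jet $l\zeta+t\,lB\zeta$ belongs to $G$. By \eqref{psi}, $\tr(lB)=0$ whenever $\det(1-l)\neq0$. By Lemma~\ref{prol}(1), this identity holds on all of $L^0$. Differentiating, we find that $B$ is orthogonal to $\fl$ for the trace form. This form is non-degenerate on the Lie algebra of a reductive algebraic subgroup of $\GL(V)$. Hence $B=0$, a contradiction. \qed

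\section{Consequences}\label{cons}

\subsection{Endomorphisms}
For morphisms, a rational trivialization is often regular.

\begin{pro}\label{regular}
Let $f\colon X\to X$ be a surjective morphism satisfying the assumptions of Theorem~\ref{A}. Suppose that there is no non-zero effective divisor $D$ with $f^*D\leq D$. Then every isospectral deformation $(\cX,F)$ of the pair $(X,f)$ over $\C[t]/(t^2)$ is isomorphic to the constant deformation.
\end{pro}

\begin{proof}
Consider the extension $0\to TX\to\mathcal E\to\mathcal O_X\to0$ that classifies $\cX$, and the map $DF\colon\mathcal E\to f^*\mathcal E$. A trivialization of the pair is a section $v$ of $\mathcal E$ that lifts $1$ and satisfies $DF(v)=f^*v$.

The deformation $\cX$ is trivial over an affine open set, so Theorem~\ref{A} provides such a section with rational coefficients. Let $D$ be its polar divisor. Since $f$ is finite and flat, the polar divisor of $f^*v$ is $f^*D$. That of $DF(v)$ is at most $D$. Hence $f^*D\leq D$, so $D=0$ and $v$ is regular.
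\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $p\colon\cX\to S$ be the projection. Let $\mathcal K$ be the kernel of
\[
p_*T\cX\to p_*F^*T\cX,\qquad v\mapsto DF(v)-F^*v.
\]
After shrinking $S$, these sheaves are locally free and their formation commutes with base change. By Proposition~\ref{regular}, the map $\mathcal K\to TS$ is surjective at a very general point. It is therefore surjective on a dense Zariski open set.

Over this set, every local holomorphic vector field lifts to an $F$-invariant vector field on $\cX$. Since $p$ is proper, the flows of these lifts identify nearby pairs $(X_s,f_s)$. The open set is connected, and the result follows.
\end{proof}

\subsection{Hyperk\"ahler manifolds}
\begin{proof}[Proof of Theorem~\ref{C}]
By \cite{Og} we have $\lambda_p=\lambda_1^{\min(p,k-p)}$, so $f$ is cohomologically hyperbolic. An effective divisor with $f^*D\leq D$ is invariant, because $f$ is an automorphism. Its class is then zero, so $D=0$.

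An invariant distribution defines an invariant saturated subsheaf of $TX$, whose first Chern class must vanish. This is impossible, because $TX$ is stable of slope $0$ by Yau's theorem and the irreducibility of the holonomy. An invariant connection has an invariant polar divisor, so it is holomorphic. The Chern classes of $X$ would then vanish \cite{At}, whereas $c_2(X)\neq0$.

Thus Proposition~\ref{regular} applies. The traces of simple cycles are holomorphic functions on $\Def(X,f)$, and the proposition says that their differentials have no common kernel in the Zariski tangent space. So finitely many of these differentials span the cotangent space, and the corresponding traces embed the germ.
\end{proof}

\subsection{Polynomial automorphisms of the plane}\label{plane}
We finish with the setting of \cite{CD}.

\begin{pro}
Every loxodromic polynomial automorphism $f$ of $\C^2$ satisfies the assumptions of Theorem~\ref{A}.
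\end{pro}

\begin{proof}
We have $\lambda_1>1=\lambda_0=\lambda_2$. No iterate of $f$ preserves an algebraic curve in $\C^2$ \cite{BS} or an algebraic foliation \cite{Br}. In particular there is no invariant distribution, and the Galois group $L\subset\GL_2(\C)$ of $Df$ is irreducible.

Suppose that $L^0$ is a torus. Then $L$ preserves a finite set of lines, and by (G1) the map $f$ preserves a web. The discriminant curve of this web is invariant, hence empty. So the web splits into foliations on $\C^2$, which is impossible. Therefore $L$ contains $\mathrm{SL}_2(\C)$.

Let $\nabla$ be an invariant connection. It has no poles in $\C^2$. Its torsion, the $1$-form $\nabla(dx\wedge dy)/(dx\wedge dy)$ and the trace-free part of its curvature are invariant tensors. They take values in representations with no non-zero $\mathrm{SL}_2(\C)$-fixed vector, so they vanish by (G2). Thus $\nabla$ is flat and torsion-free.

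The developing map of $\nabla$ is a local biholomorphism of $\C^2$ that semiconjugates $f$ to an affine map. Now $f$ has infinitely many saddle periodic points, all in one compact set \cite{BLS}. So the affine map has no eigenvalue of modulus $1$, and it has exactly one periodic point. All the periodic points of $f$ then lie in a single discrete fiber of the developing map, a contradiction.
\end{proof}

\end{document}
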